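\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Si}{Si}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}
\def\A{\mathbf{A}}
\def\B{\mathbf{B}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\G{\mathcal{G}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cn{c_{\mathrm{nor}}}

\title[Matching joint eigenvalues]{Matching joint eigenvalues through minimal extrapolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c_m$ be the least constant such that the joint eigenvalues of any two commuting $m$-tuples of Hermitian matrices, of any size, can be paired off within distance $c_m\|\sum_j(A_j-B_j)^2\|^{1/2}$. Weyl's inequality says that $c_1=1$. We determine the growth of $c_m$: it has exact order $\sqrt m$. Thus Weyl's inequality, unlike the Bauer--Fike and Hoffman--Wielandt inequalities, has no extension to tuples in this norm with a constant independent of $m$. We also prove that $c_2<1.6$. Consequently, the eigenvalues of two normal matrices $A$ and $B$ can be paired off within distance $1.6\,\|A-B\|$. The best previous constant, from the work of Bhatia, Davis and Koosis and of H\"ormander and Bernhardsson, was $2.903\ldots$. The upper bounds combine extrapolation of Fourier transforms, in the sense of Beurling, with Poincar\'e inequalities. The lower bound combines a dual certificate built from a sparse parity-check matrix with an operator of index one. Two examples show that neither upper bound can be reached through the classical inequality for spectral subspaces.
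\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

If $A$ and $B$ are Hermitian matrices of the same size, then by Weyl's inequality their eigenvalues can be paired off so that partners are at most $\|A-B\|$ apart. Here $\|\cdot\|$ is the operator norm. The proof uses the ordering of the real line, and it breaks down when the spectrum has more than one dimension. There are two basic situations of this kind.

\begin{enumerate}[(a)]
\item The eigenvalues of a \emph{normal matrix} lie in the plane. Mirsky \cite{Mir} conjectured that Weyl's inequality remains true for normal matrices. Holbrook \cite{Hol} showed that a constant larger than one is needed. Finding this constant is a long-standing problem of matrix perturbation theory, see \cite[Chapters VI and VII]{Bha}.

\item The joint eigenvalues of $m$ \emph{commuting Hermitian matrices} lie in $\R^m$. The Bauer--Fike inequality, which disregards multiplicities, extends to this setting with no loss in $m$ \cite{Pry}. So does the Hoffman--Wielandt inequality, which measures displacement in the mean square \cite{BB}. One would like to know whether the same is true of Weyl's inequality and, if not, how large the loss is.
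\end{enumerate}

\subsection{Problem statement}

A \emph{commuting tuple} is a family $\A=(A_1,\dots,A_m)$ of pairwise commuting Hermitian $n\times n$ matrices. Its joint eigenvalues, repeated according to multiplicity, are denoted by $\alpha_1,\dots,\alpha_n\in\R^m$. Let $\B$ be a second commuting tuple, with joint eigenvalues $\beta_1,\dots,\beta_n$. No commutation between $\A$ and $\B$ is assumed. We put
\[
d(\A,\B)=\min_{\pi}\max_{1\le i\le n}|\alpha_i-\beta_{\pi(i)}|,
\qquad
\|\A-\B\|=\Big\|\sum_{j=1}^m (A_j-B_j)^2\Big\|^{1/2},
\]
where $\pi$ runs over permutations and $|\cdot|$ is the Euclidean norm. The first quantity is the \emph{optimal matching distance}. The second is the norm of $\A-\B$ as an operator from $\C^n$ to $(\C^n)^m$.

The \emph{spectral variation problem} asks for the size of the least constant $c_m$ such that
\begin{equation}
\label{SV}\tag{SV}
d(\A,\B)\le c_m\|\A-\B\|
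\end{equation}
for all $n$ and all commuting $m$-tuples $\A,\B$. The case $n=1$ shows that $c_m\ge1$.

\begin{remark}[Normal matrices]
\label{rem normal}
Let $\cn$ be the least constant such that $d(A,B)\le \cn\|A-B\|$ for normal matrices of every size. A matrix is normal exactly when its real and imaginary parts commute. If $V=V_1+iV_2$ with $V_1,V_2$ Hermitian, then $V_1^2+V_2^2=\frac12(V^*V+VV^*)$ has norm at most $\|V\|^2$. Hence $\cn\le c_2$.
\end{remark}

\subsection{Background}

Bhatia, Davis and McIntosh \cite{BDM} proved that $\cn$ is finite. They reduced the question to an extremal problem for the Fourier transform, which was then studied by Bhatia, Davis and Koosis \cite{BDK} and by H\"ormander and Bernhardsson \cite{HB}. We write $E_A(S)$ for the spectral projection of $A$ associated with a set $S$.

\begin{theorem}[\cite{BDM,BDK,HB}]
\label{thm old}
Let $\kappa$ be the infimum of $\|f\|_1$ over all $f\in L^1(\R^2)$ such that $\hat f(\xi)=1/(\xi_1+i\xi_2)$ for $|\xi|\ge1$.
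\begin{enumerate}[(a)]
\item If $A,B$ are normal matrices and $S,T\subseteq\C$, then
\begin{equation}
\label{subspace}
\dist(S,T)\,\|E_B(T)E_A(S)\|\le \kappa\,\|A-B\|.
\end{equation}
\item $\cn\le\kappa$.
\item $\kappa=2.90388\ldots$.
\end{enumerate}
\end{theorem}

Part (b) follows from part (a). Indeed, Hall's marriage theorem provides sets $S,T$ with $\dist(S,T)\ge d(A,B)$ such that the ranks of $E_A(S)$ and $E_B(T)$ add up to more than $n$. The two ranges then intersect, and so $\|E_B(T)E_A(S)\|=1$.

The bound $\kappa\le\frac\pi2\Si(\pi)=2.909\ldots$ is from \cite{BDK}, and the value in part (c) is from \cite{HB}. This value is still the dimension-free bound quoted in the recent work of Tang \cite{Tan}, which refines the Hoffman--Wielandt estimate for $d(A,B)$. In the other direction, $3\times3$ examples give $\cn>1.018$, see \cite{Hol,Bha}.

The Fourier method was carried over to commuting tuples by McIntosh, Pryde and Ricker \cite{MPR} and by Pryde \cite{Pry2}, with constants that depend on $m$. To our knowledge, the growth of $c_m$ has not been determined, and it was not known whether $c_m$ is bounded.

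\subsection{Our approach}

Let $M(\R^m)$ be the space of bounded complex measures with the total variation norm, and let $\hat\mu(\xi)=\int e^{-it\cdot\xi}\,d\mu(t)$. Throughout,
\[
\Lambda=\{\xi\in\R^m\colon|\xi|\ge1\}.
\]
In the terminology of Beurling \cite{Beu} and of Benedetto and Li \cite{BL}, a measure $\nu$ is an \emph{extrapolation} of $\mu$ from $\Lambda$ if $\hat\nu=\hat\mu$ on $\Lambda$. The infimum of the norms of all extrapolations is denoted by $\epsilon(\mu,\Lambda)$.

Benedetto and Li, who work on the torus with a finite set of frequencies, approach this number from two sides. Any extrapolation bounds it from above. A bounded function with spectrum in $\Lambda$ that takes prescribed unimodular values, that is, a \emph{dual certificate}, bounds it from below. Our treatment of Problem (\ref{SV}) has a similar two-sided form: extrapolations produce matchings, and a certificate obstructs them.

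\begin{theorem}
\label{thm main}
\indent
\begin{enumerate}[(a)]
\item For every $m\ge1$,
\[
10^{-5}\sqrt m\le c_m\le\sqrt{m+9m^{2/3}}.
\]
\item We have $c_2^2\le 2.54$. In particular, any two normal matrices $A,B$ of the same size satisfy
\[
d(A,B)\le 1.6\,\|A-B\|.
\]
\item For every $m\ge2\cdot10^5$, there are commuting $m$-tuples $\A,\B$ with $A_j^2=B_j^2=I$ and
\[
\|A_j-B_j\|\le\frac{4\cdot10^4}{\sqrt m}\qquad(j=1,\dots,m),
\]
such that every pairing of their joint eigenvalues contains a pair that differs in more than $m/10$ coordinates.
\end{enumerate}
\end{theorem}

We comment on the proof and on the scope of the theorem.

\begin{enumerate}[(a)]
\item \emph{What is extrapolated}. The constant $\kappa$ is itself the value of a minimal extrapolation problem, so the link with spectral variation goes back to \cite{BDM}. We extrapolate a different object, namely a probability measure that satisfies a Poincar\'e inequality. We use it to show that a band-limited average of $e^{-it\cdot\B}e^{it\cdot\A}$ is invertible. This average may be far from the identity, and distant spectral subspaces of $\A$ and $\B$ are allowed to intersect.

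\item \emph{Limits of the subspace inequality}. Example \ref{ex plane} shows that no constant below $\pi/\sqrt2=2.22\ldots$ is possible in (\ref{subspace}). Example \ref{ex cube} shows that the analogue of (\ref{subspace}) for tuples needs a constant of order at least $m$. Hence no sharpening of that inequality gives either of our upper bounds.

\item \emph{An index obstruction}. In part (c), the joint eigenvalues lie in two distant cosets of a binary code, and $\A$ has more of them in the first coset than $\B$ does. Two ingredients are classical: the sparse parity-check matrices of Gallager \cite{Gal} and Sipser and Spielman \cite{SS}, and the supersymmetric harmonic oscillator used by Witten \cite{Wit}. Index obstructions in matrix approximation are familiar from Voiculescu's almost commuting unitaries \cite{Voi}.

\item \emph{Other norms}. We have $\|\A-\B\|\le(\sum_j\|A_j-B_j\|^2)^{1/2}$, and part (c) shows that the order is also $\sqrt m$ for this larger norm. Our upper bounds hold as well for the Clifford norm $\|\sum_j(A_j-B_j)\otimes\gamma_j\|$ used in \cite{Pry}, where the $\gamma_j$ are anticommuting Hermitian unitaries. Indeed, the normalized partial trace of the square of this operator is $\sum_j(A_j-B_j)^2$.

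\item \emph{What remains open}. The theorem settles the order of growth of $c_m$. It does not determine $\cn$, which is now confined to the interval $(1.018,1.6)$. We also do not prove a growing lower bound for the Clifford norm. No attempt was made to optimize the constant $10^{-5}$.
\end{enumerate}

\subsection{Outline}

Section \ref{sec prelim} turns the upper bounds into a question about maps from $\R^m$ to a sphere. Section \ref{sec gauss} proves the upper bound in Theorem \ref{thm main}a, and Section \ref{sec plane} proves Theorem \ref{thm main}b. Section \ref{sec certificate} constructs the certificate, and Section \ref{sec index} deduces Theorem \ref{thm main}c and the lower bound in Theorem \ref{thm main}a. The two examples are in Section \ref{sec examples}.

\section{Mathematical Theory}

\subsection{Preliminary results}
\label{sec prelim}

Both sides of (\ref{SV}) are homogeneous. To bound $c_m$ from above, it is therefore enough to bound $\|\A-\B\|$ from below when $d(\A,\B)=1$. For a map $Z\colon\R^m\to\C^n$, we write $|\nabla Z|^2=\sum_j|\partial_jZ|^2$.

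\begin{proposition}
\label{prop map}
Let $\A,\B$ be commuting $m$-tuples with $d(\A,\B)=1$, and let $v=\|\A-\B\|$. Suppose $w\in M(\R^m)$ and $\hat w=0$ on $\Lambda$. Then there is a smooth map $Z\colon\R^m\to\C^n$ such that
\begin{equation}
\label{map}
|Z|\equiv1,\qquad |\nabla Z|\le v,\qquad \int Z\,dw=0.
\end{equation}
\end{proposition}

\begin{proof}
Write $t\cdot\A=\sum_jt_jA_j$, and set
\[
U(t)=e^{-it\cdot\B}e^{it\cdot\A},\qquad Q=\int U(t)\,dw(t).
\]
Let $\{a_i\}$ and $\{b_l\}$ be orthonormal bases of joint eigenvectors of $\A$ and $\B$. The matrix of $Q$ in these two bases has entries
\[
\langle Qa_i,b_l\rangle=\hat w(\beta_l-\alpha_i)\,\langle a_i,b_l\rangle .
\]
For every permutation $\pi$, there is an index $i$ with $\beta_{\pi(i)}-\alpha_i\in\Lambda$. Hence every term in the expansion of the determinant vanishes, and $Qu=0$ for some unit vector $u$.

Let $Z(t)=U(t)u$. The first and third conditions in (\ref{map}) hold. Since each tuple commutes,
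\[
\partial_jZ(t)=ie^{-it\cdot\B}(A_j-B_j)u_t,\qquad\text{where } u_t=e^{it\cdot\A}u .
\]
Thus $|\nabla Z(t)|^2=\langle\sum_j(A_j-B_j)^2u_t,u_t\rangle\le v^2$.
\end{proof}

\subsection{Extrapolation of a Gaussian}
\label{sec gauss}

Let $\eta_s$ be the centered Gaussian probability measure on $\R^m$ with covariance $sI$. The Gaussian Poincar\'e inequality \cite[Theorem 3.20]{BLM} states that
\begin{equation}
\label{poincare}
\int f^2\,d\eta_s-\Big(\int f\,d\eta_s\Big)^2\le s\int|\nabla f|^2\,d\eta_s
\end{equation}
for every bounded real function $f\in C^1(\R^m)$. Its constant does not depend on $m$. The dimension enters our estimate only through $\epsilon(\eta_s,\Lambda)$.

\begin{proposition}
\label{prop gauss}
Let $s>0$ and $\epsilon=\epsilon(\eta_s,\Lambda)$.
\begin{enumerate}[(a)]
\item If $\epsilon<1$, then $c_m^2\le s/(1-\epsilon^2)$.
\item If $s>m$, then $\epsilon^2\le 8m/(s-m)^2$.
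\end{enumerate}
\end{proposition}

\begin{proof}
\indent
\begin{enumerate}[(a)]
\item Let $d(\A,\B)=1$, and let $\nu$ be an extrapolation of $\eta_s$ from $\Lambda$. Apply Proposition \ref{prop map} with $w=\eta_s-\nu$. Then
\[
\Big|\int Z\,d\eta_s\Big|=\Big|\int Z\,d\nu\Big|\le\|\nu\| .
\]
Summing (\ref{poincare}) over the real coordinates of $Z$ gives $1-\|\nu\|^2\le sv^2$. Taking the infimum of $\|\nu\|$, we obtain $v^2\ge(1-\epsilon^2)/s$.

\item Write $d\eta_s=g^2\,dt$, where $g(t)=(2\pi s)^{-m/4}e^{-|t|^2/(4s)}$. Let $g_0\in L^2(\R^m)$ be the function whose Fourier transform equals $\hat g$ for $|\xi|\le1/2$ and vanishes elsewhere. The Fourier transform of $g_0^2\in L^1(\R^m)$ is continuous and supported in the closed unit ball, so it vanishes on $\Lambda$. Hence $(g^2-g_0^2)\,dt$ is an extrapolation of $\eta_s$, and
\[
\epsilon\le\|g-g_0\|_2\,\|g+g_0\|_2\le2\|g-g_0\|_2 .
\]
The function $(2\pi)^{-m}|\hat g|^2$ is the Gaussian density with covariance $I/(4s)$. By Plancherel's theorem, $\|g-g_0\|_2^2$ is the probability that a chi-square variable with $m$ degrees of freedom exceeds $s$. This variable has mean $m$ and variance $2m$, so Chebyshev's inequality bounds the probability by $2m/(s-m)^2$. \qedhere
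\end{enumerate}
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm main}a]
Let $u=m^{-1/3}\le1$ and $s=m(1+4u)$. Proposition \ref{prop gauss} gives $\epsilon^2\le u/2$ and
\[
c_m^2\le\frac{m(1+4u)}{1-u/2}\le m(1+4u)(1+u)\le m(1+9u). \qedhere
\]
\end{proof}

\subsection{The planar case}
\label{sec plane}

When $m=2$, we gain by separating the radial and angular parts of $Z$. The two parts share one gradient bound, and a radial measure $w$ sees only the first of them. For $r\ge0$, define
\[
k(r)=\frac{\cos r}{1-4r^2/\pi^2},\qquad \rho(r)=\Big(1-\frac{r^2}{10}\Big)_+^2 .
\]
The function $k$ is the one behind the bound $\frac\pi2\Si(\pi)$ of \cite{BDK}; recall that $\Si(r)=\int_0^r u^{-1}\sin u\,du$. The role of the Gaussian is now played by the radial probability measure that gives mass $\rho(r)$ to $\{|t|>r\}$.

\begin{proposition}
\label{prop kernel}
\indent
\begin{enumerate}[(a)]
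\item The function $w(t)=-k'(|t|)/(2\pi|t|)$ belongs to $L^1(\R^2)$, and $\hat w=0$ on $\Lambda$.
\item $\int_0^\infty|k|\,dr=\frac\pi2\Si(\pi)<2.9091$.
\item If $x=r^2/10\le1$, then
\[
x(1.05-0.74x)\le k(r)-\rho(r)\le x(1.053-0.67x).
\]
\item Let $\omega=\frac23r\rho$ on $[0,\sqrt5]$ and $\omega=1.1\,|k-\rho|$ on $(\sqrt5,\infty)$. Then
\[
\omega\ge\tfrac23r\rho,\qquad
\int_0^\infty\frac{(k-\rho)^2}{\omega}\,dr\le1,\qquad
\int_0^\infty\big(\omega-\tfrac23r\rho\big)\,dr\le0.87 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Direct integration gives
\begin{equation}
\label{k rep}
k(r)=\frac\pi2\int_0^1\cos\frac{\pi s}2\,\cos(rs)\,ds .
\end{equation}
\begin{enumerate}[(a)]
\item Since $k'(r)=O(r^{-2})$ at infinity, $w$ is integrable. By (\ref{k rep}),
\[
w(t)=\frac14\int_0^1 s^2\cos\frac{\pi s}2\ \frac{\sin(s|t|)}{s|t|}\,ds .
\]
The last factor is the mean of $e^{is(t_1\zeta_1+t_2\zeta_2)}$ over $\zeta$ in the unit sphere of $\R^3$. Thus $w$ is the inverse Fourier transform of a finite measure carried by the closed unit disc. Since $\hat w$ is continuous, it vanishes on $\Lambda$.

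\item The primitive of $k$ that vanishes at $0$ is $\frac\pi4[\Si(r-\frac\pi2)+\Si(r+\frac\pi2)]$. The function $k$ changes sign exactly at the points $(l+\frac12)\pi$, $l\ge1$. With $s_l=\Si(l\pi)$, we find
\[
\int_0^\infty|k|\,dr=\frac\pi4\Big(s_1+s_2+\sum_{l\ge1}(-1)^l(s_{l+2}-s_l)\Big)=\frac\pi2s_1,
\]
and $s_1=1.851937\ldots$.

\item On the whole real line, the cosine lies below its Taylor polynomial of degree four and above that of degree six. By (\ref{k rep}), the same is true of $k$. Hence $k(r)=1-k_1r^2+k_2r^4-\vartheta k_3r^6$ for some $\vartheta=\vartheta(r)\in[0,1]$, where
\[
k_1=\frac12-\frac4{\pi^2},\qquad k_2=\frac1{24}-\frac{4k_1}{\pi^2},\qquad k_3=\frac1{720}-\frac{4k_2}{\pi^2}.
\]
For $x\le1$, we have $\rho=(1-x)^2$, and therefore
\[
k-\rho=(1.0528\ldots)x-(0.6719\ldots)x^2-\vartheta\,(0.0595\ldots)x^3 .
\]
Both inequalities follow.

\item The first assertion needs proof only for $1/2\le x<1$. In this range, part (c) gives
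\[
\frac{1.1(k-\rho)}{x(1-x)}\ge1.1\Big(0.74+\frac{0.31}{1-x}\Big)\ge1.496,
\]
whereas
\[
\frac{\frac23r\rho}{x(1-x)}=\frac23\sqrt{\frac{10}x}\,(1-x)\le\frac{\sqrt{20}}3<1.491 .
\]

Next, $k\ge\rho$ on the support of $\rho$, and $\int_0^\infty\rho\,dr=\frac8{15}\sqrt{10}>1.6865$. By part (c),
\[
\int_0^{\sqrt5}(k-\rho)\,dr\ge\sqrt5\Big(\frac{1.05}6-\frac{0.74}{20}\Big)>0.3085 .
\]
Together with part (b), this yields
\[
\int_{\sqrt5}^\infty|k-\rho|\,dr<2.9091-1.6865-0.3085<0.915 .
\]
Using $dr/r=dx/(2x)$ and the upper bound in part (c), we also have
\begin{align*}
\int_0^{\sqrt5}\frac{(k-\rho)^2}{\omega}\,dr
&\le\frac34\int_0^{1/2}x\Big(0.67+\frac{0.383}{1-x}\Big)^2dx\\
&=\frac34\Big(\frac{0.4489}8+0.51322\big(\log2-\tfrac12\big)+0.146689(1-\log2)\Big)<0.151 .
\end{align*}
The second assertion follows because $0.151+0.915/1.1<1$. The third follows because $\int_{\sqrt5}^\infty\frac23r\rho\,dr=5/36$ and $1.1\cdot0.915-5/36<0.87$. \qedhere
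\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}b]
Let $\A,\B$ be commuting pairs with $d(\A,\B)=1$. Take $w$ from Proposition \ref{prop kernel}a and $Z$ from Proposition \ref{prop map}. We must show that $1\le2.54\,v^2$.

We use polar coordinates $(r,\theta)$, and $\langle\,\cdot\,\rangle$ denotes the mean over $\theta$. Put
\[
F(r)=\langle Z\rangle,\qquad Y=Z-F,\qquad M=\int_0^\infty(-\rho')F\,dr .
\]
Since $-\rho'$ is a probability density on $[0,\infty)$,
\begin{equation}
\label{split}
1=\int_0^\infty(-\rho')(1-|F|^2)\,dr+\int_0^\infty(-\rho')|F-M|^2\,dr+|M|^2 .
\end{equation}
We estimate the three terms in turn.

Both $Y$ and $\partial_rY$ have mean zero on every circle. Hence $\langle|Y|^2\rangle=1-|F|^2$. By Wirtinger's inequality, $\langle|Y|^2\rangle\le\langle|\partial_\theta Y|^2\rangle$, and so
\[
|F'|^2+\big\langle|\partial_rY|^2+r^{-2}|Y|^2\big\rangle\le\langle|\nabla Z|^2\rangle\le v^2 .
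\]
In particular, $|F'|\le v$, and
\[
\frac d{dr}(1-|F|^2)\le2\langle|Y|\,|\partial_rY|\rangle\le r\,(v^2-|F'|^2).
\]
We multiply by $\rho$ and integrate by parts. Since $|F(0)|=1$ and $\int_0^\infty r\rho\,dr=5/3$, we get
\begin{equation}
\label{term1}
\int_0^\infty(-\rho')(1-|F|^2)\,dr\le\frac53v^2-\int_0^\infty r\rho\,|F'|^2\,dr .
\end{equation}

The second term is a variance, which we bound by the method of Cacoullos \cite{Cac}. For $a<b$, the Cauchy--Schwarz inequality gives $|F(b)-F(a)|^2\le\frac12(b^2-a^2)\int_a^b|F'|^2r^{-1}\,dr$. Therefore
\[
\int_0^\infty(-\rho')|F-M|^2\,dr=\iint_{a<b}|F(b)-F(a)|^2\rho'(a)\rho'(b)\,da\,db
\le\int_0^\infty\Theta(r)\frac{|F'|^2}r\,dr,
\]
where $\Theta(r)=\iint_{a<r<b}\frac12(b^2-a^2)\rho'(a)\rho'(b)\,da\,db$. In the variable $x=r^2/10$, the measure $-\rho'\,dr$ becomes $2(1-x)\,dx$ on $[0,1]$, which has mean $1/3$. Thus $\Theta(r)=0$ for $x\ge1$, while for $x\le1$,
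\[
\Theta(r)=5\int_x^1\big(u-\tfrac13\big)\,2(1-u)\,du=\frac{10}3x(1-x)^2=\frac13r^2\rho(r).
\]
It follows that
\begin{equation}
\label{term2}
\int_0^\infty(-\rho')|F-M|^2\,dr\le\frac13\int_0^\infty r\rho\,|F'|^2\,dr .
\end{equation}

Finally, the condition $\int Z\,dw=0$ reads $\int_0^\infty(-k')F\,dr=0$. We subtract this from the definition of $M$ and integrate by parts, using $k(0)=\rho(0)$, to find $M=\int_0^\infty(\rho-k)F'\,dr$. By the Cauchy--Schwarz inequality and Proposition \ref{prop kernel}d,
\begin{equation}
\label{term3}
|M|^2\le\int_0^\infty\omega\,|F'|^2\,dr .
\end{equation}

Insert (\ref{term1})--(\ref{term3}) into (\ref{split}). Since $\omega\ge\frac23r\rho$ and $|F'|\le v$,
\[
1\le\frac53v^2+\int_0^\infty\big(\omega-\tfrac23r\rho\big)|F'|^2\,dr\le\Big(\frac53+0.87\Big)v^2\le2.54\,v^2 .
\]
Hence $c_2^2\le2.54<1.6^2$. The assertion about normal matrices follows from Remark \ref{rem normal}.
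\end{proof}

\subsection{A certificate on the discrete cube}
\label{sec certificate}

We turn to the lower bound, for which we replace $\R^m$ by the group $\F_2^m$. For a vector over $\F_2$, the symbol $|\cdot|$ denotes the Hamming weight. Two points $t,t'$ are \emph{adjacent} if $|t+t'|=1$. From now on,
\[
m\ge2\cdot10^5,\qquad N=\lfloor m/2\rfloor,\qquad q=\Big\lfloor\frac m{2\cdot10^5}\Big\rfloor\ge\frac m{4\cdot10^5}.
\]
The next proposition is standard in coding theory, cf.\ \cite{Gal,SS}. We include the proof to fix the constants.

\begin{proposition}
\label{prop code}
\indent
\begin{enumerate}[(a)]
\item There is an $N\times m$ matrix $H$ over $\F_2$, with at most five ones in each column, such that $|Ht|\ge|t|$ whenever $|t|\le2q$.
\item Let $C\subseteq\F_2^m$ be the row space of $H$. There is $z\in\F_2^m$ such that every element of $z+C$ has weight larger than $m/10$.
\end{enumerate}
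\end{proposition}

\begin{proof}
\indent
\begin{enumerate}[(a)]
\item Let each column of $H$ be the sum of five standard basis vectors of $\F_2^N$, all drawn independently and uniformly. Fix $t$ of weight $l$, where $1\le l\le2q$. Then $Ht$ is a sum of $5l$ draws. If $r$ of them repeat an earlier draw, then $|Ht|\ge5l-2r$. Hence $|Ht|<l$ requires more than $2l$ repetitions, an event of probability at most $2^{5l}(5l/N)^{2l}$.

There are at most $(em/l)^l$ vectors of weight $l$. Since $N\ge m/3$ and $l/m\le10^{-5}$, the probability that $H$ fails is at most
\[
\sum_{l=1}^{2q}\Big(7200\,e\,\frac lm\Big)^l\le\sum_{l\ge1}5^{-l}<1 .
\]

\item The space $C$ has at most $2^{m/2}$ elements. By the entropy bound, a Hamming ball of radius $m/10$ has at most $2^{0.47m}$ elements. So the balls of this radius centered in $C$ do not cover $\F_2^m$. \qedhere
\end{enumerate}
\end{proof}

We fix such $H$ and $z$, and we set
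\[
L=\ker H=C^\perp,\qquad \chi(t)=(-1)^{z\cdot t}.
\]
A function $f$ on $\F_2^m$ is $L$-periodic exactly when its Fourier spectrum lies in $C$. It satisfies $f(t+\ell)=\chi(\ell)f(t)$ for all $\ell\in L$ exactly when its spectrum lies in $z+C$, far from the origin.

Regard $Ht$ as a point of $\{0,1\}^N\subseteq\R^N$, and let $y(t)=4q^{-1/2}Ht\in\R^N$. The map $y$ is $L$-periodic, and
\begin{equation}
\label{y}
|y(t)-y(s)|^2=\frac{16}q\,|H(t+s)| .
\end{equation}
In particular, adjacent points $t,t'$ satisfy $|y(t)-y(t')|\le\delta$, where $\delta=4\sqrt{5/q}$.

The certificate is a vector-valued function of $t$ that depends on a parameter $x\in\R^N$. It has spectrum in $z+C$, it has length one wherever $y(t)$ is near $x$, and yet it varies slowly.

\begin{proposition}
\label{prop certificate}
There are a finite-dimensional real Euclidean space $\mathcal V$ and smooth compactly supported maps $\varphi_t\colon\R^N\to\mathcal V$, for $t\in\F_2^m$, with the following properties.
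\begin{enumerate}[(a)]
\item $\varphi_{t+\ell}=\chi(\ell)\varphi_t$ for all $\ell\in L$.
\item $|\varphi_t(x)|=1$ whenever $|x-y(t)|\le1$.
\item $|\varphi_t(x)-\varphi_{t'}(x)|\le2\delta$ for all $x$, whenever $t$ and $t'$ are adjacent.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal V$ have an orthonormal basis $\{e_u\}$ indexed by $u\in\F_2^N$. Choose a smooth function $\psi\ge0$ on $\R^N$ that is positive exactly on $\{|x|<2\}$. Choose also a smooth $2$-Lipschitz function $\zeta\colon\R^N\to[0,1]$ that equals one on $\{|x|\le1\}$ and has compact support in $\{|x|<2\}$. Define
\[
p_t(x)=\sum_{s\colon|s+t|\le q}\psi(x-y(s))\,\chi(s)\,e_{Hs}.
\]
Two indices $s$ in this sum differ in at most $2q$ places, so their images $Hs$ are distinct by Proposition \ref{prop code}a. Hence $|p_t(x)|\ge\psi(x-y(t))>0$ when $|x-y(t)|<2$. For such $x$ we set
\[
\varphi_t(x)=\zeta(x-y(t))\,\frac{p_t(x)}{|p_t(x)|},
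\]
and we set $\varphi_t(x)=0$ otherwise. This map is smooth and compactly supported, and it satisfies (b). The substitution $s\mapsto s+\ell$ proves (a).

Let $t,t'$ be adjacent. We claim that
\begin{equation}
\label{same direction}
|\varphi_t(x)-\varphi_{t'}(x)|=|\zeta(x-y(t))-\zeta(x-y(t'))|,
\end{equation}
which implies (c). This is clear if one of the two values of $\zeta$ is zero. Otherwise both $y(t)$ and $y(t')$ are at distance less than $2$ from $x$. If $s$ contributes a nonzero term to $p_t(x)$, then $|s+t|\le q$ and $|y(s)-y(t)|<4$. By Proposition \ref{prop code}a and (\ref{y}),
\[
|s+t|\le|H(s+t)|<q .
\]
Thus $|s+t'|\le q$, and $s$ contributes the same term to $p_{t'}(x)$. By symmetry, $p_t(x)=p_{t'}(x)$, and (\ref{same direction}) follows.
\end{proof}

\subsection{From the certificate to unequal multiplicities}
\label{sec index}

We now take an operator of index one whose kernel is concentrated near the point $y(t)$, and we use $\varphi_t$ to couple it to a copy of opposite index. The result is invertible and varies slowly with $t$.

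\begin{proposition}
\label{prop unitary}
There are finite-dimensional Hilbert spaces $\G_+,\G_-$ with $\dim\G_+>\dim\G_-$, and unitary operators
\[
W_t\colon\G_+\oplus\G_-\to\G_-\oplus\G_+\qquad(t\in\F_2^m),
\]
with the following properties. Here $J_\ell=I\oplus\chi(\ell)I$ on either direct sum.
\begin{enumerate}[(a)]
\item $W_{t+\ell}=J_\ell W_tJ_\ell$ for all $\ell\in L$.
\item $\|W_t-W_{t'}\|\le6\delta$ whenever $t$ and $t'$ are adjacent.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the oscillator.} Let $\lambda_i$ be exterior multiplication by the $i$-th basis vector on $\bigwedge\C^N$. Put $\sigma_i=\lambda_i+\lambda_i^*$ and $\tau_i=\lambda_i-\lambda_i^*$. These $2N$ operators anticommute with one another, and $\sigma_i^2=I=-\tau_i^2$. For $h>0$ and $y\in\R^N$, define the symmetric operator
\[
D_y=\sum_{i=1}^N\big(h\,\tau_i\partial_i+(x_i-y_i)\sigma_i\big)
\]
on the Schwartz functions in $\mathcal F=L^2(\R^N)\otimes\bigwedge\C^N$. It exchanges forms of even and odd degree. The anticommutation relations give $\|D_y-D_{y'}\|=|y-y'|$ and
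\begin{equation}
\label{oscillator}
D_y^2=-h^2\Delta+|x-y|^2+h(2\deg-N),
\end{equation}
where $\deg$ multiplies a form by its degree.

Products of Hermite functions and basis forms diagonalize $D_0^2$. The eigenvalues are $0,2h,4h,\dots$, and each has finite multiplicity. The kernel is spanned by the Gaussian $e^{-|x|^2/(2h)}$ in degree zero. On every other eigenspace, $D_0$ is a bijection between the even and odd parts. Let $\mathcal F^{(r)}$ be the sum of the eigenspaces with eigenvalue at most $r$, where $r\ge1$ is an integer. Its even and odd parts then satisfy
\begin{equation}
\label{index}
\dim\mathcal F^{(r)}_+=\dim\mathcal F^{(r)}_-+1 .
\end{equation}

\emph{Step 2: coupling.} Using anticommuting Hermitian unitaries, choose a real-linear map $\gamma$ from $\mathcal V$ to the Hermitian $K\times K$ matrices, for some $K$, such that $\gamma(u)^2=|u|^2I$. On $\mathcal F\otimes\C^K$, let $\Phi_t$ be multiplication by $\gamma(\varphi_t(x))$, and let $D_y$ act on the first factor. The operator $\Phi_t$ preserves the degree. On two copies of $\mathcal F\otimes\C^K$, define
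\[
X_t=\begin{pmatrix}D_{y(t)}&\Phi_t\\ \Phi_t&-D_{y(t)}\end{pmatrix}.
\]
By Proposition \ref{prop certificate}a,c,
\begin{equation}
\label{X}
X_{t+\ell}=J_\ell X_tJ_\ell\quad(\ell\in L),\qquad \|X_t-X_{t'}\|\le3\delta\quad(t,t'\text{ adjacent}).
\end{equation}
The diagonal entries of $X_t^2$ equal $D_{y(t)}^2+|\varphi_t|^2$. By (\ref{oscillator}) and Proposition \ref{prop certificate}b, they are bounded below by
\[
|x-y(t)|^2+|\varphi_t(x)|^2-hN\ge1-hN .
\]
The off-diagonal entries are $\pm[D_{y(t)},\Phi_t]=\pm h\sum_i\tau_i\otimes\gamma(\partial_i\varphi_t)$. There are finitely many maps $\varphi_t$, and they do not depend on $h$, so these entries have norm $O(h)$. We fix $h$ so small that
\begin{equation}
\label{gap}
\|X_tu\|\ge\tfrac34\|u\|
\end{equation}
for all $t$ and all Schwartz functions $u$.

\emph{Step 3: truncation.} Let $\Pi_r$ be the orthogonal projection onto the two copies of $\mathcal F^{(r)}\otimes\C^K$. We claim that, for large $r$,
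\begin{equation}
\label{gap2}
\|\Pi_rX_tu\|\ge\tfrac12\|u\|\qquad\text{for all $t$ and all $u$ in the range of $\Pi_r$.}
\end{equation}
Write $X_t=\mathcal D+P_t$, where $\mathcal D=D_0\oplus(-D_0)$ commutes with $\Pi_r$ and $P_t$ is bounded. If the claim fails, then for one $t$ and a sequence $r\to\infty$ there are unit vectors $u_r=\Pi_ru_r$ with $\|\Pi_rX_tu_r\|<1/2$. Then $\|\mathcal Du_r\|\le1/2+\|P_t\|$. Since $\mathcal D^2$ has compact resolvent, the vectors $u_r$ lie in a compact set. Hence
\[
(I-\Pi_r)X_tu_r=(I-\Pi_r)P_tu_r\to0,
\]
and $\limsup\|X_tu_r\|\le1/2$. This contradicts (\ref{gap}).

Fix $r$ satisfying (\ref{gap2}), and let $\G_\pm=\mathcal F^{(r)}_\pm\otimes\C^K$. By (\ref{index}), $\dim\G_+=\dim\G_-+K$.

\emph{Step 4: the unitaries.} Let $Y_t$ be the compression of $X_t$ to the range of $\Pi_r$. It is a Hermitian matrix with no eigenvalue in $(-1/2,1/2)$, and it inherits both relations in (\ref{X}). It exchanges the complementary subspaces $\G_+\oplus\G_-$ and $\G_-\oplus\G_+$, where the two summands refer to the two copies. The unitary matrix $\sgn Y_t=Y_t(Y_t^2)^{-1/2}$ exchanges them too. Let $W_t$ be its restriction to $\G_+\oplus\G_-$. Property (a) follows from (\ref{X}).

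For (b), we use the formula $\sgn Y_t=\lim_{R\to\infty}\frac1\pi\int_{-R}^R(Y_t-is)^{-1}\,ds$. The resolvent identity gives
\[
\|\sgn Y_t-\sgn Y_{t'}\|\le\frac1\pi\int_\R\frac{\|Y_t-Y_{t'}\|}{\frac14+s^2}\,ds=2\|Y_t-Y_{t'}\|\le6\delta . \qedhere
\]
\end{proof}

Let $R_j$ be the operator on functions on $\F_2^m$ that flips the $j$-th coordinate of the argument. The $R_j$ are commuting Hermitian unitaries. The character $t\mapsto(-1)^{\xi\cdot t}$ is a joint eigenfunction with joint eigenvalue $((-1)^{\xi_1},\dots,(-1)^{\xi_m})$, and we label this eigenvalue by $\xi\in\F_2^m$.

\begin{proof}[Proof of Theorem \ref{thm main}c]
Let $\mathcal H$ be the space of functions $u\colon\F_2^m\to\G_+\oplus\G_-$ such that $u(t+\ell)=J_\ell u(t)$ for all $\ell\in L$, with the $\ell^2$ norm. Define $\mathcal H'$ in the same way, with values in $\G_-\oplus\G_+$. Both spaces are invariant under every $R_j$. By Proposition \ref{prop unitary}a, the formula $(Wu)(t)=W_tu(t)$ defines a unitary operator $W\colon\mathcal H\to\mathcal H'$. On $\mathcal H$, set
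\[
A_j=R_j,\qquad B_j=W^*R_jW .
\]
These are commuting tuples with $A_j^2=B_j^2=I$. If $t'$ is obtained from $t$ by flipping the $j$-th coordinate, then $(B_ju-A_ju)(t)=(W_t^*W_{t'}-I)u(t')$. By Proposition \ref{prop unitary}b,
\[
\|A_j-B_j\|\le6\delta=24\sqrt{5/q}\le\frac{4\cdot10^4}{\sqrt m}.
\]

The first component of a function in $\mathcal H$ or $\mathcal H'$ is an arbitrary function with spectrum in $C$. The second is an arbitrary function with spectrum in $z+C$. Thus all joint eigenvalues of $\A$ and $\B$ have labels in $C\cup(z+C)$. Each label in $C$ has multiplicity $\dim\G_+$ for $\A$, but only $\dim\G_-$ for $\B$. Every pairing must therefore match some label in $C$ with a label in $z+C$. By Proposition \ref{prop code}b, these differ in more than $m/10$ coordinates.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm main}a]
For $m\ge2\cdot10^5$, the tuples just constructed satisfy $\|\A-\B\|\le4\cdot10^4$ and $d(\A,\B)\ge2\sqrt{m/10}$. Hence $c_m\ge10^{-5}\sqrt m$. For smaller $m$, the bound follows from $c_m\ge1$.
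\end{proof}

\section{Examples}
\label{sec examples}

In both examples the two operators, or tuples, are unitarily equivalent, so their matching distance is zero. Nevertheless, their spectral subspaces move by more than the constants of Theorem \ref{thm main} would allow in (\ref{subspace}).

\subsection{Normal matrices}

\begin{example}
\label{ex plane}
On the torus $(\R/2\pi\Z)^2$, consider the Lipschitz function
\[
\phi(t)=\sum_{l\in\Z^2}(-1)^{l_1+l_2}\Big(\frac\pi2-|t-\pi l|\Big)_+ .
\]
It satisfies $|\nabla\phi|\le1$ almost everywhere and $\|\phi\|_\infty=\pi/2$, and it changes sign when either coordinate is shifted by $\pi$. Identify a frequency $l$ with $l_1+il_2\in\C$. Let $S$ consist of the frequencies with both coordinates even, and $T$ of those with both coordinates odd, so that $\dist(S,T)=\sqrt2$. Multiplication by $\phi$ maps the $L^2$ functions with spectrum in $S$ to functions with spectrum in $T$, and it has norm $\pi/2$ on this subspace.

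Let $A$ and $\Phi$ be the compressions of $-i(\partial_1+i\partial_2)$ and of multiplication by $\phi$ to the frequencies $|l|\le r$. Then $A$ is diagonal with eigenvalues $l_1+il_2$. We have $\|[A,\Phi]\|\le1$, and $\|E_A(T)\Phi E_A(S)\|\to\pi/2$ as $r\to\infty$. For $s>0$, the normal matrix $B=e^{-is\Phi}Ae^{is\Phi}$ satisfies $\|A-B\|\le s$ and
\[
\|E_B(T)E_A(S)\|=\|E_A(T)e^{is\Phi}E_A(S)\|=s\,\|E_A(T)\Phi E_A(S)\|+O(s^2).
\]
Letting $s\to0$ and then $r\to\infty$, we see that $\kappa$ cannot be replaced in (\ref{subspace}) by any number below $\pi/\sqrt2$. In particular, $\cn$ is strictly smaller than the best constant in the subspace inequality.
\end{example}

\subsection{Long tuples}

\begin{example}
\label{ex cube}
We keep the notation of Sections \ref{sec certificate} and \ref{sec index}. By Proposition \ref{prop code}a, the Hamming balls of radius $q$ centered at the points of $L$ are disjoint. Hence the function
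\[
\phi(t)=\frac\pi2\sum_{\ell\in L}\chi(\ell)\Big(1-\frac{|t+\ell|}q\Big)_+
\]
changes by at most $\pi/(2q)$ between adjacent points. On $\ell^2(\F_2^m)$, let $A_j=R_j$ and $B_j=e^{-i\phi}R_je^{i\phi}$. Then $\|\A-\B\|\le\pi\sqrt m/(2q)$.

Let $S$ and $T$ be the sets of joint eigenvalues labeled by $C$ and by $z+C$, so that $\dist(S,T)\ge2\sqrt{m/10}$. The indicator function $u$ of $L$ has spectrum in $C$, while $e^{i\phi}u=i\chi u$ has spectrum in $z+C$. Thus $u$ lies in the ranges of both $E_\A(S)$ and $E_\B(T)$, although
\[
\frac{\dist(S,T)}{\|\A-\B\|}\ge\frac{4q}{\pi\sqrt{10}}\ge10^{-6}m .
\]
Any proof of (\ref{SV}) that works by ruling out such intersections therefore gives a constant of order at least $m$, whereas the true order is $\sqrt m$.
\end{example}

\end{document}
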